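\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathscr{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\lambda}
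\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\low}{\operatorname{low}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title{A necessary and sufficient condition for the controllability of the discrete-spectrum Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
{\bf Abstract}
We characterize approximate controllability of the bilinear Schr\"odinger equation when the uncontrolled Hamiltonian is bounded from below and has compact resolvent. Resonances and degeneracies are allowed, and the control operators may be unbounded. The system is controllable if and only if the frequency components of the control operators satisfy a Lie algebra rank condition. Moreover, in contrast with the finite-dimensional case, controllability of the wave function implies that of the density matrix and of the propagator. This implication fails if either assumption on the uncontrolled Hamiltonian is dropped. Explicit characterizations are derived for a particle in an interval and for the harmonic oscillator.
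\end{quotation}

\section{Introduction}

This paper deals with the approximate controllability of the bilinear Schr\"odinger equation
\begin{equation}\label{eq}
i\frac{d\psi}{dt}(t)=\big(H_0+u_1(t)H_1+\dots+u_p(t)H_p\big)\psi(t),
\end{equation}
which models a closed quantum system subject to $p$ external fields. The state $\psi$ lies in an infinite-dimensional Hilbert space and the drift Hamiltonian $H_0$ has discrete spectrum. The example to keep in mind is $H_0=-\Delta+V$, with $H_1,\dots,H_p$ multiplication operators.

In finite dimension the problem is completely understood. Controllability of the propagator is decided by the Lie algebra rank condition, or equivalently by the symmetries of two copies of the system \cite{ZS}. Controllability of the wave function is strictly weaker, because the symplectic group acts transitively on the sphere \cite{AD}.

In infinite dimension, Chambrion, Mason, Sigalotti and Boscain \cite{CMSB} proved approximate controllability when the gaps between consecutive eigenvalues of $H_0$ are $\Q$-linearly independent and $H_1$ couples consecutive eigenstates. Their hypothesis was weakened in \cite{BCCS} to the existence of a chain of non-resonant transitions connecting all the levels. It was weakened again in \cite{BCS} to the Lie--Galerkin condition, which asks that arbitrarily large Galerkin approximations be controllable by frequencies that do not couple them to the remaining levels (see also \cite{CS}). For bounded control operators, Keyl \cite{Keyl} gave a sufficient condition in terms of a strongly closed Lie algebra. All these results give sufficient conditions only. Recently Lonigro \cite{Lon} obtained a necessary and sufficient one when the control operators are rank-one projections, and showed that for such systems the usual notions of controllability coincide.

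Our aim is to give a necessary and sufficient condition for general, possibly unbounded, control operators, assuming about the spectrum of $H_0$ only that the eigenvalues tend to $+\infty$. The condition is that the Lie algebra generated by the frequency components of $H_1,\dots,H_p$ has full truncations of every order. Brackets are thus computed \emph{before} truncating. The condition is sufficient for the controllability of the propagator, and necessary for the controllability of a single wave function up to a phase. All the intermediate notions are therefore equivalent. To our knowledge, neither the necessity nor this equivalence was known in such generality, even for bounded control operators.

The characterization yields criteria that are easy to check. For instance, if the system does not decompose as a direct sum, then \emph{one} non-resonant transition suffices for controllability. We also show that a particle in an interval is controllable by a dipolar field for every bounded potential $V$, and that the harmonic oscillator is controllable by a bounded potential vanishing at infinity if and only if this potential is not even.

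The proof of sufficiency uses the enlargement technique of \cite{JK}, averaging as in \cite{BCCS,BCS}, and recurrence as in \cite{CMSB,Keyl}. The additional step is to realize brackets of unbounded operators which need not generate a flow. Necessity is the harder part. We work with the symmetries of an arbitrary number of copies of the system, in the spirit of \cite{ZS} and of Tannaka duality. The key point is that, if the wave function is controllable, then every eigenstate of $H_0$ is a ground state of another Hamiltonian which commutes with $H_0$ and with all these symmetries.

Section~\ref{s-frame} contains the definitions and the main results, which are specialized to Schr\"odinger operators in Section~\ref{s-schr}. Sections~\ref{s-proof} and~\ref{s-compact} contain the proofs. Section~\ref{s-ex} presents the two examples above, and a third one showing that the assumption on the spectrum cannot be removed.

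\section{Framework and statement of the main results}\label{s-frame}

Let $\HH$ be an infinite-dimensional complex Hilbert space, with scalar product linear in the second variable. We write $xy^*$ for the operator $v\mapsto\la y,v\ra x$.

\begin{defn}\label{def-sys}
Let $U\subset\R^p$. We call \eqref{eq}, with $u(t)\in U$, a \emph{discrete-spectrum system} if:
\begin{itemize}
\item[(H1)] $H_0$ is self-adjoint and has an orthonormal basis $(\phi_n)_{n\in\N}$ of eigenvectors, whose eigenvalues $\lb_n$ have finite multiplicity;
\item[(H2)] $H_1,\dots,H_p$ are symmetric operators from $\D=\operatorname{span}\{\phi_n\mid n\in\N\}$ to $\HH$, and $H(u)=H_0+\sum_lu_lH_l$ is essentially self-adjoint on $\D$ for every $u\in U$;
\item[(H3)] $U$ spans $\R^p$ and its closure contains $0$.
\end{itemize}
The system is \emph{confining} if $\lb_n\to+\infty$, that is, if $H_0$ is bounded from below and has compact resolvent.
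\end{defn}

Hypothesis (H2) is the one used in \cite{BCCS,BCS}. For $p=1$ one may take $U=(0,\delta)$, as in \cite{CMSB}, or $U=\{0,\delta\}$. Controls are piecewise constant, so that a \emph{propagator} is a finite product of operators $e^{-itH(u)}$ with $t\ge0$ and $u\in U$. We denote by $\RR$ the closure of the set of propagators in the unitary group $\mathbf U(\HH)$, for the strong topology. It is a semigroup.

Let $\D_\lb=\ker(H_0-\lb)$, let $E_\lb$ be the orthogonal projection on $\D_\lb$, and let $\Pi_n$ be the one on $\operatorname{span}(\phi_1,\dots,\phi_n)$. An operator $X:\D\to\D$ is \emph{homogeneous of degree} $\omega\in\R$ if $X\D_\lb\subset\D_{\lb+\omega}$ for every $\lb$. It then has an adjoint $X^*:\D\to\D$, of degree $-\omega$. The \emph{frequency components} of $X:\D\to\HH$ are the homogeneous operators
\[
X^{[\omega]}=\sum_\lb E_{\lb+\omega}XE_\lb:\D\to\D,\qquad\omega\in\R .
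\]

\begin{defn}
Let $\g$ be the complex Lie algebra of operators on $\D$ generated by the $H_l^{[\omega]}$, for $1\le l\le p$ and $\omega\in\R$. The \emph{rank condition} holds if
\[
\{\Pi_nX\Pi_n\mid X\in\g\}=\mathfrak{gl}(n,\C)\qquad\text{for every }n\in\N.
\]
\end{defn}

The algebra $\g$ is closed under adjoints and is the sum of its homogeneous parts $\g_\omega$.

\begin{defn}
A \emph{symmetry of order $k$} is a bounded operator on $\HH^{\otimes k}$ commuting with $g^{\otimes k}$ for every $g\in\RR$. It is \emph{trivial} if it is a linear combination of permutations of the factors.
\end{defn}

Our main result is as follows.

\begin{theorem}\label{main}
For a confining discrete-spectrum system the following properties are equivalent.
\begin{itemize}
\item[(a)] For some unit vector $\psi_0$, the set $\{e^{i\theta}g\psi_0\mid\theta\in\R,\ g\in\RR\}$ is dense in the unit sphere.
\item[(b)] The system is approximately controllable: $\RR\psi_0$ is dense in the unit sphere for every unit vector $\psi_0$.
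\item[(c)] For any two unitarily equivalent density matrices $\rho_0,\rho_1$ one has $\inf_{g\in\RR}\|g\rho_0g^*-\rho_1\|=0$.
\item[(d)] $\RR=\mathbf U(\HH)$.
\item[(e)] The rank condition holds.
\item[(f)] All symmetries, of all orders, are trivial.
\end{itemize}
The implication (e)$\Rightarrow$(d) holds for every discrete-spectrum system, confining or not.
\end{theorem}

A confining system with these properties will simply be called \emph{controllable}.

\begin{rem}
Theorem~\ref{main} contains the main theorem of \cite{CMSB} and, for eigenvalues of finite multiplicity, the approximate controllability statements of \cite{BCCS,BCS}. Indeed, under the hypotheses of \cite{CMSB} or \cite{BCCS}, $\g$ contains $\phi_m\phi_n^*$ for all the edges $(m,n)$ of a connected graph on $\N$. Under those of \cite{BCS}, $\Pi_n\g\Pi_n\supset\mathfrak{sl}(n,\C)$ for infinitely many $n$. Both properties imply (e). Notice also that the proof of (e)$\Rightarrow$(d) does not use essential self-adjointness. It works for any choice of self-adjoint extensions of the $H(u)$.
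\end{rem}

There are two evident obstructions to controllability. The system is \emph{reducible} if an orthogonal projection other than $0$ and $I$ commutes with all the propagators, and \emph{irreducible} otherwise. It \emph{splits} if, for some integer $d\ge2$, there is a unitary identification $\HH=\HH'\otimes\C^d$ under which $\D=\D'\otimes\C^d$ and
\[
H_l=H_l'\otimes I+I\otimes H_l''\quad\text{on }\D,\qquad l=0,\dots,p,
\]
with $H''_l$ Hermitian. In the latter case the propagators map product states to product states. In many situations there is no other obstruction.

\begin{theorem}\label{compact}
Consider a confining discrete-spectrum system such that, for some $l\ge1$ and $\omega\in\R$, the operator $H_l^{[\omega]}$ is nonzero and compact. Then the system is controllable if and only if it is irreducible and does not split.
\end{theorem}

\begin{corol}\label{irr}
A confining discrete-spectrum system is controllable if and only if it is irreducible, in each of the following cases:
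\begin{itemize}
\item[(1)] some $H_l^{[\omega]}$ has rank one;
\item[(2)] $H_1,\dots,H_p$ are compact;
\item[(3)] $p=1$ and $H_1^{[\omega]}$ is compact for every $\omega\ne0$.
\end{itemize}
\end{corol}

Case (1) replaces the infinite chain of non-resonant transitions of \cite{BCCS} by a single one. For confining drifts, case (2) extends the characterization of \cite{Lon} from rank-one projections to compact operators.

\section{Confining Schr\"odinger operators}\label{s-schr}

Let $\HH=L^2(\Omega,\C)$ and $H_0=-\Delta+V$, and let $H_l$ be the multiplication by a real function $W_l$. Assume either that
\begin{itemize}
\item[(i)] $\Omega\subset\R^N$ is open and bounded, $V,W_l\in L^\infty(\Omega,\R)$, and Dirichlet conditions are imposed; or that
\item[(ii)] $\Omega=\R^N$, $V\in L^1_{\rm loc}(\R^N,\R)$ is bounded from below and tends to $+\infty$ at infinity, and $W_l^2\le C(1+|V|)$.
\end{itemize}
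In both cases $H_0$, defined by its quadratic form, is bounded from below and has compact resolvent (see \cite[Section~3]{CMSB}). Moreover $\|W_l\psi\|^2\le C'\la\psi,(H_0+C')\psi\ra$ for some $C'$, so that $W_l$ is $H_0$-bounded with relative bound zero. The Kato--Rellich theorem then gives (H2).

\begin{corol}
If (i) or (ii) holds and $U$ satisfies (H3), then properties (a)--(f) are equivalent for the equation $i\partial_t\psi=(-\Delta+V+\sum_lu_lW_l)\psi$.
\end{corol}

Control potentials of faster growth are covered whenever (H2) can be verified.

\section{Proof of Theorem~\ref{main}}\label{s-proof}

The implications (d)$\Rightarrow$(b)$\Rightarrow$(a) are obvious. We also have (d)$\Rightarrow$(c), because a density matrix is a norm limit of operators of finite rank, and (c)$\Rightarrow$(a), by considering pure states. We prove (e)$\Rightarrow$(d) in Section~\ref{ss-suff} and (f)$\Rightarrow$(e) in Section~\ref{ss-sym}. Sections~\ref{ss-s}--\ref{ss-weights} are devoted to (a)$\Rightarrow$(f).

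By a \emph{finite matrix} we mean a linear combination of the operators $\phi_m\phi_n^*$. Limits of operators defined on $\D$ are understood pointwise.

\subsection{Sufficiency of the rank condition}\label{ss-suff}

In this subsection the system is not assumed to be confining. We say that a skew-symmetric operator $X:\D\to\HH$ is \emph{tangent} if, for every finite-dimensional $F\subset\D$, every $\eps>0$ and every small enough $h>0$, there is a strongly continuous curve $g:[0,h]\to\RR$ such that $g(0)=I$ and
\begin{equation}\label{tangent}
\|(g(t)-I-tX)|_F\|\le\eps h\qquad\text{for }0\le t\le h.
\end{equation}
Clearly $-iH(u)$ is tangent for $u\in U$.

\begin{lem}\label{cone}
Tangent operators form a convex cone, closed under limits. If $X$ is tangent and $\D$ is an increasing union of finite-dimensional $X$-invariant subspaces, then $e^{tX}\in\RR$ for every $t\in\R$, and $-X$ is tangent.
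\end{lem}

\begin{proof}
Stability under positive multiples and limits is immediate. Let $X,X'$ be tangent, with curves $g,g'$, and let $v$ run over a basis of $F$. Then
\[
g(t)g'(t)v-v-t(X+X')v=t(g(t)-I)X'v+O(\eps h).
\]
Choose $w\in\D$ with $\|w-X'v\|\le\eps$, and include $w$ in the subspace on which $g$ satisfies \eqref{tangent}. The right-hand side is then $O(\eps h+h^2)$. Hence $X+X'$ is tangent.

Now let $F$ be $X$-invariant, $t>0$, and $h=t/n$ with $n$ large. We have $\|(g(h)-e^{hX})|_F\|\le2\eps h$, and a telescoping sum gives $\|(g(h)^n-e^{tX})|_F\|\le2\eps t$. Thus $e^{tX}\in\RR$. By recurrence, $e^{-tX}|_F$ is a limit of operators $e^{sX}|_F$ with $s>0$. Hence $e^{-tX}\in\RR$ as well.
\end{proof}

Let $\kk$ be the real vector space of all $X:\D\to\D$ such that $X$ and $-X$ are tangent.

\begin{lem}\label{bracket}
The space $\kk$ is a Lie algebra, and $X-X^*\in\kk$ for every $X\in\g$.
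\end{lem}

\begin{proof}
We first show that \eqref{tangent} improves to second order. Fix $X\in\kk$ and $F$, and put $T_X(s)=I+sX+s^2X^2/2$. Given $\sigma\in(0,1]$, apply \eqref{tangent} on $F+XF+X^2F$ with $\eps=\sigma^2$ and $h=\sigma/n\le\sigma^2$, for $n$ large. Since
\[
(I+tX)T_X(r)-T_X(r+t)=\tfrac12\big(tr^2X^3-t^2X^2\big),
\]
we have $\|(g(t)T_X(r)-T_X(r+t))|_F\|\le Ch\sigma^2$ for $0\le t\le h$ and $0\le r\le\sigma$, where $C$ depends only on $X$ and $F$. Take $t=s/n$ and sum over $r=0,t,\dots,(n-1)t$. As $g(t)$ is unitary, the continuous curve $G_X(s)=g(s/n)^n$ satisfies
\[
\|(G_X(s)-T_X(s))|_F\|\le C\sigma^3,\qquad0\le s\le\sigma .
\]
Given $X,Y\in\kk$, apply this to $\pm X$ and $\pm Y$ on the span of the images of $F$ by the words of length at most $6$ in $X,Y$. On $F$ we obtain
\[
G_X(s)G_Y(s)G_{-X}(s)G_{-Y}(s)=I+s^2[X,Y]+O(\sigma^3),\qquad 0\le s\le\sigma .
\]
Setting $s=\sqrt t$, we see that $[X,Y]$ is tangent, and so is $[Y,X]$. Thus $\kk$ is a Lie algebra.

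By (H3) and Lemma~\ref{cone}, $\pm iH_0$ are tangent and $e^{itH_0}\in\RR$ for all $t\in\R$. Fix $u\in U$. Then $B=-i\sum_lu_lH_l$ is tangent, and so is
\[
e^{itH_0}Be^{-itH_0}=\sum_\omega e^{i\omega t}B^{[\omega]}.
\]
On each eigenvector of $H_0$ this series is orthogonal, hence converges uniformly in $t$. Take its mean over $[0,T]$ against the nonnegative weight $1+\operatorname{Re}(\bar ze^{i\omega t})$, with $|z|\le1$ and $\omega\ne0$, and let $T\to\infty$. We find that
\[
B^{[0]}+\tfrac12\big(zB^{[\omega]}+\bar zB^{[-\omega]}\big)
\]
is tangent. For $z=0$, Lemma~\ref{cone} gives $B^{[0]}\in\kk$. Hence $zB^{[\omega]}+\bar zB^{[-\omega]}\in\kk$ for every $z$. Since $U$ spans $\R^p$, the complex Lie algebra $\kk+i\kk$ contains every $H_l^{[\omega]}$, and therefore $\g$. Finally, if $X=X_1+iX_2$ with $X_1,X_2\in\kk$, then $X-X^*=2X_1$.
\end{proof}

Assume (e), and let $T$ be a multiple of some $\phi_m\phi_n^*$. For $j\ge m,n$ choose $X_j\in\g$ with $\Pi_jX_j\Pi_j=T$. We may replace $X_j$ by its component of degree $\lb_m-\lb_n$. Since the eigenspaces are finite-dimensional, we then have $X_j\to T$ and $X_j^*\to T^*$. By Lemmas~\ref{cone} and~\ref{bracket}, every skew-Hermitian finite matrix is tangent and its exponential belongs to $\RR$. These exponentials are strongly dense in $\mathbf U(\HH)$, which proves (d).

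\subsection{From symmetries to the rank condition}\label{ss-sym}

In the rest of Section~\ref{s-proof} and in Section~\ref{s-compact} the system is confining. Adding a constant to $H_0$ does not affect (a), (e) or (f), so we assume that $0=\lb_1\le\lb_2\le\cdots$. We write $\D_{\le\lb}=\bigoplus_{a\le\lb}\D_a$ and denote by $P_\lb$ the orthogonal projection on this space.

An operator $X$ acts on the algebraic tensor power $\D^{\otimes k}$ by
\[
X^{(k)}=X\otimes I\otimes\dots\otimes I+\dots+I\otimes\dots\otimes I\otimes X.
\]
The eigenspaces of the closure of $H_0^{(k)}$ are finite-dimensional and their sum is $\D^{\otimes k}$. We call \emph{module} a subspace of $\D^{\otimes k}$ invariant under $X^{(k)}$ for all $X\in\g\cup\{H_0\}$.

\begin{lem}\label{sym}
A bounded operator $Q$ on $\HH^{\otimes k}$ is a symmetry if and only if it preserves $\D^{\otimes k}$ and commutes there with $X^{(k)}$ for all $X\in\g\cup\{H_0\}$. In particular, the orthogonal projection on the closure of a module is a symmetry.
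\end{lem}

\begin{proof}
Since $e^{itH_0}\in\RR$, a symmetry $Q$ commutes with the spectral projections of $H_0^{(k)}$, and so preserves $\D^{\otimes k}$. By differentiation it commutes there with $H(u)^{(k)}$ for $u\in U$. It therefore commutes with each $H_l^{(k)}$ and with its frequency components $(H_l^{[\omega]})^{(k)}$.

Conversely, summing over $\omega$, we see that $Q$ commutes with $H(u)^{(k)}$ on $\D^{\otimes k}$. By (H2) and \cite[Theorem~VIII.33]{RS} this operator is essentially self-adjoint. Hence $Q$ commutes with the group $(e^{-itH(u)})^{\otimes k}$ that it generates.

A module is the sum of its intersections with the eigenspaces of $H_0^{(k)}$. Thus $\D^{\otimes k}$ is the direct sum of the module and of its orthogonal, which is again a module because $\g^*=\g$. This gives the last assertion.
\end{proof}

The next lemma turns information on all tensor powers into information on the Lie algebra. We write $\eta\cdot\xi^{k-1}=\frac d{dt}\big|_{t=0}(\xi+t\eta)^{\otimes k}$.

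\begin{lem}\label{orbit}
Let $\mathcal V=\bigoplus_{a\in\R}\mathcal V_a$ be a graded complex vector space such that $\bigoplus_{a\le b}\mathcal V_a$ is finite-dimensional for every $b$. Let $\fa=\bigoplus_\omega\fa_\omega$ be a complex Lie algebra of operators on $\mathcal V$, spanned by homogeneous ones. Let $\xi\in\mathcal V_a\setminus\{0\}$ be annihilated by $\fa_{<0}$, and let $\eta\in\mathcal V_{a+\omega}$ with $\omega>0$. If, for every $k$, the smallest $\fa$-invariant subspace of $\mathcal V^{\otimes k}$ containing $\xi^{\otimes k}$ contains $\eta\cdot\xi^{k-1}$, then $\eta\in\fa_\omega\xi$.
\end{lem}

\begin{proof}
The algebra $\fa_{\ge0}$ acts on the finite-dimensional space $\bar{\mathcal V}=\mathcal V/\mathcal V_{>a+\omega}$. The image $\mathfrak n$ of $\fa_{>0}$ consists of nilpotent matrices, so $\exp\mathfrak n$ is an algebraic group. Let $G_0$ be the algebraic group of the degree-preserving automorphisms of $\bar{\mathcal V}$ that normalize $\mathfrak n$. Then $G=G_0\exp\mathfrak n$ is an algebraic group containing the nonzero scalars. Its Lie algebra $\Lie G_0+\mathfrak n$ contains the image of $\fa_{\ge0}$.

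An orbit of a complex algebraic group is smooth and open in its Zariski closure \cite[\S1.8]{Borel}. The closure of $G\xi$ is therefore a cone whose Zariski tangent space at $\xi$ is $(\Lie G)\xi$. The part of degree $a+\omega$ of this space is $\fa_\omega\xi$. If $\eta\notin\fa_\omega\xi$, there is a homogeneous polynomial $f$, of some degree $k$, vanishing on $G\xi$ and such that $df_\xi(\eta)\ne0$.

Write $f(v)=\ell(v^{\otimes k})$ with $\ell$ linear. Then $\ell$ vanishes on the span of the vectors $(g\xi)^{\otimes k}$, $g\in G$, which is invariant under $\fa_{\ge0}$. By the Poincar\'e--Birkhoff--Witt theorem, $\xi^{\otimes k}$ generates the same subspace under $\fa_{\ge0}$ as under $\fa$. Hence $df_\xi(\eta)=\ell(\eta\cdot\xi^{k-1})=0$, a contradiction.
\end{proof}

Assume (f). Fix $m\ge0$, write $F=\D_{\le m}=\operatorname{span}(\phi_1,\dots,\phi_r)$, and choose $n$ with $\lb_n>2m$. The vector $\xi=\phi_1\wedge\dots\wedge\phi_r\in\D^{\otimes r}$ is annihilated by $\g_{<0}$. For $j\le r$ let $T_j=\phi_n\phi_j^*$, which has degree larger than $m$.

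By Lemma~\ref{sym} and (f), the projection on the module generated by $\xi^{\otimes k}$ commutes with $T_j^{(rk)}$. This module therefore contains $(T_j^{(r)}\xi)\cdot\xi^{k-1}$. Lemma~\ref{orbit}, with $\mathcal V=\D^{\otimes r}$, provides $X_j\in\g$, of the same degree as $T_j$, such that $X_j^{(r)}\xi=T_j^{(r)}\xi$. Both $X_j$ and $T_j$ map $F$ into $F^\perp$, so this equality means that $X_j|_F=T_j|_F$. Since moreover $X_i^*F=0$, we get
\[
\Pi_r[X_i^*,X_j]\Pi_r=\phi_i\phi_j^*,\qquad1\le i,j\le r.
\]
As $r$ is arbitrarily large, (e) follows.

\subsection{Operators commuting with all the symmetries}\label{ss-s}

Let $\s$ be the set of all $X:\D\to\D$ such that, for every $k$, $X^{(k)}$ commutes on $\D^{\otimes k}$ with all the symmetries of order $k$. It is a complex Lie algebra containing $\g$ and $H_0$. It contains the limits and the adjoints of its elements, whenever these map $\D$ into $\D$.

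Suppose that $\h\subset\s$ is a real vector space of real diagonal operators in an orthonormal eigenbasis $(\phi_n)$ of $H_0$, and write $h\phi_n=\mu_n(h)\phi_n$. For $X\in\s$ and a linear form $\alpha$ on $\h$, let $X_\alpha$ be obtained from the matrix of $X$ by keeping only the entries $(m,n)$ with $\mu_m-\mu_n=\alpha$. Then
\begin{equation}\label{comp}
X_\alpha\in\s .
\end{equation}
Indeed, finitely many columns of $X$ contain finitely many nonzero entries. By Lagrange interpolation, $X_\alpha$ agrees on these columns with $q(\ad h)X$, for some $h\in\h$ and some polynomial $q$.

The following proposition is related to the classification of finitary Lie algebras \cite{Bar}. The lower bound on the spectrum allows a direct proof.

\begin{prop}\label{finite}
Assume that the system is irreducible and that $\s$ contains a nonzero finite matrix. If this matrix has rank one, or if the system does not split, then (f) holds.
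\end{prop}

\begin{proof}
Let $\f$ be the Lie algebra of the finite matrices in $\s$, and let $\mathcal A$ be the associative algebra (without unit) that it generates. Both are closed under adjoints and under brackets with $\g$ and $H_0$. By Lemma~\ref{sym}, the only nonzero module in $\D$ is $\D$.

Let $e\in\mathcal A$ be a nonzero orthogonal projection of minimal rank $d$. Then $e\mathcal Ae=\C e$, and the formula $a^*b=\la a,b\ra e$ defines a scalar product on $\D'=\mathcal Ae$. The map $a\otimes v\mapsto av$ is an isometry from $\D'\otimes e\D$ into $\D$. For $X\in\g\cup\{H_0\}$ we have
\begin{equation}\label{split}
X(av)=([X,a]e)\,v+a\,(eXe)v .
\end{equation}
The image of the isometry is thus a module, and so $\D=\D'\otimes\C^d$. Elements of $\mathcal A$ act on the first factor only, so their ranks are multiples of $d$. Summing \eqref{split} over the frequency components of $H_l$ gives $H_l=H_l'\otimes I+I\otimes eH_le$. Under either hypothesis, therefore, $d=1$. Since $\mathcal A\supset\mathcal Ae\mathcal A$, it follows that $\mathcal A$ contains all finite matrices.

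Let $\f^m=\{w\in\f\mid w=wP_m\}$, and let $\f^m\D$ be the sum of the ranges of its elements. Since $\mathcal A\D=\D$, we can fix $m$ such that $\phi_1\in\f^m\D$. For $X\in\g_{\ge0}$ we have $[X,\f^m]\subset\f^m$, and the identity $Xw=[X,w]+wX$ shows that $X$ preserves $\f^m\D$. By the Poincar\'e--Birkhoff--Witt theorem, $\f^m\D$ contains the module generated by $\phi_1$, which is $\D$. Hence $\f^m$ contains nonzero homogeneous elements of arbitrarily large degree.

Fix $M\ge m$ and $F=\D_{\le M}$. Choose $Z_1,\dots,Z_q\in\f$ generating an associative algebra that contains $\operatorname{End}(F)$, and $M'\ge M$ such that $Z_j=Z_jP_{M'}$ for all $j$. Take a nonzero homogeneous $w\in\f^m$ of degree larger than $M'$. Then $Z_jw=0$ for all $j$, so that
\[
wZ_{j_1}\cdots Z_{j_r}=[\dots[w,Z_{j_1}],\dots,Z_{j_r}]\in\f .
\]
Thus $w\operatorname{End}(F)\subset\f$. In particular there is a unit vector $\eta\perp F$ such that $\eta y^*\in\f$ for all $y\in F$. For $x,y\in F$ we get
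\[
[x\eta^*,\eta y^*]=xy^*-\la y,x\ra\,\eta\eta^*\in\s .
\]
As $M\to\infty$ we have $\eta\eta^*\to0$. Hence $\s$ contains all finite matrices.

A symmetry of order $k$ then commutes with $\Pi_n^{(k)}$, so it preserves $(\Pi_n\HH)^{\otimes k}$, where it commutes with $\mathfrak{gl}(n,\C)$. By Schur--Weyl duality its restriction to this space is a combination of permutations, and the combination is unique for $n\ge k$. This proves (f).
\end{proof}

\subsection{Turning an eigenstate into a ground state}\label{ss-ground}

Assume (a) until the end of Section~\ref{s-proof}. By Proposition~\ref{finite}, it suffices to show that the system is irreducible and that $\s$ contains a finite matrix of rank one.

\begin{claim}\label{bos}
The system is irreducible and, for every $k$, the only nonzero module contained in $\Sym^k\D$ is $\Sym^k\D$. Moreover, for every $\eta\in\D\setminus\{0\}$ there are arbitrarily large $\omega$ such that $\g_\omega\eta\ne0$.
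\end{claim}

\begin{proof}
Let $Q$ be a symmetry of order $k$. The continuous function $\psi\mapsto\la\psi^{\otimes k},Q\psi^{\otimes k}\ra$ is invariant under $\RR$ and under phases. By (a) it is constant on the unit sphere. By polarization, the compression of $Q$ to the symmetric tensors is a multiple of the identity. Together with Lemma~\ref{sym}, this proves the first sentence.

Lemma~\ref{orbit} now gives $\g_\omega\phi_1=\D_\omega$ for all $\omega>0$. The vectors $\eta$ annihilated by $\g_\omega$ for all large $\omega$ form a module, since $XY\eta=[X,Y]\eta+YX\eta$. This module does not contain $\phi_1$, so it is zero.
\end{proof}

Let $\mathcal G$ be the group generated by $\RR$. The next claim is a statement of exact controllability in projection. As in \cite{CS}, it rests on a topological argument.

\begin{claim}\label{proj}
For every nonzero $x\in\D_\lb$ there are $g\in\mathcal G$ and $c\in\C$ such that $P_\lb\,g(c\phi_1)=x$.
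\end{claim}

\begin{proof}
Write $P=P_\lb$, $F=\D_{\le\lb}$ and $r=\dim F$. We first construct $y\in\D$ with $Py=x$, and homogeneous $Y_1,\dots,Y_r\in\g$ of degree less than $-\lb$, such that $PY_1y,\dots,PY_ry$ is a basis of $F$.

Start with $y=x$. Suppose that $PY_1y,\dots,PY_jy$ are independent, with $0\le j<r$, and choose $\eta\in F\setminus\{0\}$ orthogonal to them. By Claim~\ref{bos} there is a homogeneous $X\in\g$ with $X\eta\ne0$, whose degree exceeds $\lb$ and is so large that $X^*y=0$ and $PY_iX=0$ for $i\le j$. Replace $y$ by $y+X\eta$ and put $Y_{j+1}=X^*$. The vectors $Py,PY_1y,\dots,PY_jy$ are unchanged, while $\la\eta,PY_{j+1}y\ra=\|X\eta\|^2\ne0$. This completes the construction.

Denote by $X_1,\dots,X_{2r}$ the operators $Y_j-Y_j^*$ and $i(Y_j+Y_j^*)$. They belong to $\kk$ by Lemma~\ref{bracket}. As $PY_j^*=0$, the map $L:t\mapsto\sum_jt_jPX_jy$ is an isomorphism from $\R^{2r}$ onto $F$. Joining the curves given by \eqref{tangent} for $X_j$ and $-X_j$, on the span of $y,X_1y,\dots,X_{2r}y$, we obtain continuous curves $g_j:[-h,h]\to\RR$.

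By (a), both $\phi_1$ and $y/\|y\|$ can be approached from $\psi_0$ up to a phase. Hence there are $g_0\in\mathcal G$ and $c\in\C$ with $\|g_0(c\phi_1)-y\|\le\eps h$. Then
\[
P\,g_1(t_1)\cdots g_{2r}(t_{2r})\,g_0(c\phi_1)=x+Lt+\rho(t),\qquad t\in[-h,h]^{2r},
\]
where $\rho$ is continuous and $\|\rho(t)\|\le C(\eps h+h^2)$, with $C$ independent of $\eps,h\le1$. For $\eps$ and $h$ small, $-L^{-1}\rho$ maps the cube into itself. By Brouwer's theorem it has a fixed point, at which the right-hand side equals $x$.
\end{proof}

The following construction is modeled on the Bruhat decomposition. In finite dimension, $K$ would be a conjugate of $H_0$ by an element of the Weyl group.

\begin{prop}\label{K}
For every eigenvector $x$ of $H_0$ there is a symmetric $K\in\s$ of degree zero, having the same eigenvalues as $H_0$ with the same multiplicities, such that $Kx=0$.
\end{prop}

\begin{proof}
The \emph{lowest component} of a nonzero vector of $\HH^{\otimes k}$ is its first nonzero projection on an eigenspace of $H_0^{(k)}$. For a finite-dimensional subspace $S$, let $\low S$ be the span of the lowest components of its nonzero elements. Filtering $S$ by the spectral subspaces of $H_0^{(k)}$ associated with the intervals $[\lb,\infty)$, one sees that $\dim\low S=\dim S$.

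Let $g$ be given by Claim~\ref{proj} and put $L_a=\low(g\D_{\le a})$ for $a\ge0$. These subspaces of $\D$ are $H_0$-invariant and increase with $a$. Moreover $\dim L_a=\dim\D_{\le a}$ and $x\in L_0$. Their union is $\D$. Indeed, $P_\lb g\D$ is dense in the finite-dimensional space $\D_{\le\lb}$, hence equal to it, so every nonzero vector of $\D_\lb$ is the lowest component of a vector of $g\D$.

Let $K:\D\to\D$ be the symmetric operator whose spectral subspace associated with $[0,a]$ is $L_a$. It has degree zero, it has the same eigenvalues as $H_0$ with the same multiplicities, and $Kx=0$. It remains to show that $K\in\s$.

Let $S_a$ and $S'_a$ be the spectral subspaces of $H_0^{(k)}$ and $K^{(k)}$ associated with $[0,a]$. They have the same finite dimension. The lowest component of a tensor product is the tensor product of the lowest components. Therefore
\[
S'_a=\sum_{a_1+\dots+a_k\le a}L_{a_1}\otimes\dots\otimes L_{a_k}\subset\low(g^{\otimes k}S_a),
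\]
and equality holds because the dimensions agree. A symmetry $Q$ of order $k$ commutes with $g^{\otimes k}$ and with the spectral projections of $H_0^{(k)}$. Hence it preserves $g^{\otimes k}S_a$, and also $\low(g^{\otimes k}S_a)=S_a'$. The same holds for the symmetry $Q^*$. So $Q$ commutes with the orthogonal projection on each $S'_a$, and thus with $K^{(k)}$.
\end{proof}

\begin{claim}\label{trans}
Let $x$ and $K$ be as in Proposition~\ref{K}, with $\|x\|=1$. Then $\s x=\D$. Moreover, there is a symmetric $Z\in\s$ such that $\la x,Zx\ra<\la y,Zy\ra$ for every unit vector $y\in\ker K$ orthogonal to $x$.
\end{claim}

\begin{proof}
Grade $\D$ by the eigenvalues of $K$, and let $\fa$ be the span of the elements of $\s$ that are homogeneous for this grading. Then $\fa^*=\fa$ and, by \eqref{comp}, every $\fa$-invariant subspace of $\D^{\otimes k}$ is a module. Claim~\ref{bos} and Lemma~\ref{orbit} give $\fa_\omega v=\ker(K-\omega)$ for all $\omega>0$ and all nonzero $v\in\ker K$.

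Given nonzero $v,v'\in\ker K$, we can thus choose $\omega>0$ and $X,X'\in\fa_\omega$ with $Xv=X'v'\ne0$. Then $\la v',[X'^*,X]v\ra=\|Xv\|^2\ne0$. Since $v'$ is arbitrary, $\fa_0v=\ker K$. In particular $\s x=\D$.

The restriction $\mathfrak l$ of $\fa_0$ to the finite-dimensional space $\ker K$ is irreducible and closed under adjoints. By highest weight theory it contains a Hermitian $Z_0$ whose smallest eigenvalue is simple, with eigenvector $x_0$. Decompose $\mathfrak l$ under $\ad Z_0$. Since $\mathfrak lx_0=\ker K$, every vector of $\ker K$ orthogonal to $x_0$ can be written as $Xx_0=(X-X^*)x_0$, with $X$ in the positive part of $\mathfrak l$.

The exponentials of the skew-Hermitian elements of $\mathfrak l$ therefore generate a group of isometries of the projective space of $\ker K$ for which the orbit of $\C x_0$ is open. An open orbit of a group of isometries is closed, so the action is transitive. Conjugating $Z_0$, we obtain a Hermitian element of $\mathfrak l$ whose smallest eigenvalue is simple with eigenvector $x$. Take for $Z$ the symmetric part of one of its preimages in $\fa_0$.
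\end{proof}

\subsection{Construction of an operator of rank one}\label{ss-weights}

The argument below is the one classically used for minuscule representations. Let $\h$ be a maximal real vector space of commuting symmetric elements of $\s$ of degree zero. It contains $H_0$. Choose the eigenbasis $(\phi_n)$ so that it diagonalizes $\h$. Call \emph{weights} the corresponding linear forms $\mu_n$ on $\h$, and denote their set by $\Lambda$. By maximality, an element of $\s$ commuting with $\h$ belongs to $\h+i\h$.

By Claim~\ref{trans} and \eqref{comp}, for all $m,n$ there is $X\in\s$ such that
\begin{equation}\label{root}
X=X_{\mu_m-\mu_n},\qquad X\phi_n=\phi_m .
\end{equation}
If $\mu_m=\mu_n$, then $X\in\h+i\h$ is diagonal, and so $m=n$. The weights are thus distinct, and we may index the basis by $\Lambda$. By \eqref{comp}, the diagonal part of any symmetric element of $\s$ belongs to $\h$.

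\begin{claim}\label{line}
No three distinct weights are collinear.
\end{claim}

\begin{proof}
Suppose that $\mu=t\nu+(1-t)\nu'$, with $0<t<1$ and $\nu\ne\nu'$. Then
\[
\la\phi_\mu,Y\phi_\mu\ra=t\la\phi_\nu,Y\phi_\nu\ra+(1-t)\la\phi_{\nu'},Y\phi_{\nu'}\ra
\]
for every symmetric $Y\in\s$. Let $K$ and $Z$ be associated with $x=\phi_\mu$. Since $K\ge0$, the choice $Y=K$ shows that $\phi_\nu,\phi_{\nu'}\in\ker K$. The choice $Y=Z$ then contradicts Claim~\ref{trans}.
\end{proof}

Let $\gamma\ne0$ be a difference of weights. Call \emph{$\gamma$-pair} a pair of weights $(\mu,\mu+\gamma)$. By Claim~\ref{line}, distinct $\gamma$-pairs are disjoint. By \eqref{root}, $\s$ contains a nonzero operator
\[
X=\sum c_\mu\,\phi_{\mu+\gamma}\phi_\mu^*,
\]
the sum being over the $\gamma$-pairs. On the element $[X,X^*]$ of $\h$, the weights $\mu+\gamma$ and $\mu$ of a $\gamma$-pair take the values $|c_\mu|^2$ and $-|c_\mu|^2$, and the weights lying in no $\gamma$-pair vanish. In particular $2|c_\mu|^2=\gamma([X,X^*])$ does not depend on the pair. After normalization we obtain $h_\gamma\in\h$ such that, for $\mu\in\Lambda$,
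\begin{equation}\label{coroot}
\mu(h_\gamma)=\begin{cases}1&\text{if }\mu-\gamma\in\Lambda,\\-1&\text{if }\mu+\gamma\in\Lambda,\\0&\text{otherwise.}\end{cases}
\end{equation}
If there is only one $\gamma$-pair, then $X$ is a finite matrix of rank one. The next claim therefore completes the proof of Theorem~\ref{main}.

\begin{claim}
For some $\gamma$ there is exactly one $\gamma$-pair.
\end{claim}

\begin{proof}
Say that $\alpha,\beta\ne0$ \emph{span a parallelogram at $\mu$} if $\mu$, $\mu+\alpha$, $\mu+\beta$ and $\mu+\alpha+\beta$ are weights. By Claim~\ref{line}, in this case $\alpha+\beta\ne0$, and neither $\mu-\beta$ nor $\mu+2\alpha+\beta$ is a weight. By \eqref{coroot}, $(\mu+\alpha)(h_{\alpha+\beta})=0$ while $\mu(h_{\alpha+\beta})=-1$. Exchanging also the roles of $\alpha$ and $\beta$, we get
\begin{equation}\label{par}
\alpha(h_{\alpha+\beta})=\beta(h_{\alpha+\beta})=1 .
\end{equation}

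If there is no parallelogram, any $\gamma$ has the required property. Otherwise, let $\alpha,\beta$ span a parallelogram at $\mu$ and put $\gamma=\alpha+\beta$. Suppose that $(\nu,\nu+\gamma)$ is a second $\gamma$-pair, and put $\delta=\nu-\mu\ne0$.

By \eqref{coroot}, $\mu(h_\alpha)=-1$ and $(\mu+\gamma)(h_\alpha)=1$, so $\gamma(h_\alpha)=2$. This forces $\nu(h_\alpha)=-1$, that is, $\nu+\alpha\in\Lambda$. Likewise $\nu+\beta\in\Lambda$. Thus all the points of $\mu+\{0,\alpha\}+\{0,\beta\}+\{0,\delta\}$ are weights. By Claim~\ref{line}, $\alpha+\delta$ and $\beta+\delta$ are nonzero.

Each of the couples $(\alpha,\beta+\delta)$, $(\beta,\alpha+\delta)$ and $(\gamma,\delta)$ therefore spans a parallelogram at $\mu$. For $h=h_{\gamma+\delta}$, \eqref{par} gives $\alpha(h)=\beta(h)=\gamma(h)=1$. This contradicts $\gamma=\alpha+\beta$.
\end{proof}

\section{Systems with a compact frequency component}\label{s-compact}

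\subsection{Proof of Theorem~\ref{compact}}

A system that is reducible or splits does not satisfy (b). Conversely, assume that the system is irreducible and does not split. By Proposition~\ref{finite} and Theorem~\ref{main}, it is enough to find a nonzero finite matrix in $\s$.

Let $X=H_l^{[\omega]}$ be nonzero and compact. Passing to the adjoint, we may assume that $\omega\ge0$. Put $Z=X$ if $\omega=0$, and $Z=[X^*,X]$ if $\omega>0$. In the second case
\[
\operatorname{tr}(ZP_\lb)=\|XP_\lb\|_{\rm HS}^2-\|XP_{\lb-\omega}\|_{\rm HS}^2,
\]
which is positive for the smallest $\lb$ such that $XP_\lb\ne0$. In both cases $Z\in\g$ is nonzero, compact, symmetric and of degree zero. In a suitable eigenbasis, $Z\phi_n=z_n\phi_n$ with $z_n\to0$.

Since $Z$ is not scalar, its eigenspaces are not modules. So some homogeneous $Y\in\g$ has a nonzero entry $(m,n)$ with $c=z_m-z_n\ne0$. By \eqref{comp}, keeping only the entries of $Y$ with $z_m-z_n=c$ gives a nonzero element of $\s$. Each row and each column of $Y$ has finitely many nonzero entries, and $z_m-z_n\to0$ as $m,n\to\infty$. This element is therefore a finite matrix.\qed

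\subsection{Proof of Corollary~\ref{irr}}

Assume that the system is irreducible. Case (1) follows from Proposition~\ref{finite}. In case (2) every $H_l^{[\omega]}$, $l\ge1$, is compact, because $X\mapsto X^{[\omega]}$ preserves finite matrices and does not increase the operator norm. In cases (2) and (3), irreducibility implies that $H_l^{[\omega]}\ne0$ for some $l$ and some $\omega\ne0$. Theorem~\ref{compact} thus applies, and we must exclude a splitting.

Suppose that there is one. Take an orthonormal eigenbasis $(v_j)$ of $H_0''$ and an infinite orthonormal sequence $(a_n)$ of eigenvectors of $H_0'$. For $i\ne j$ and every $n$,
\[
\la v_i,H_l''v_j\ra=\la a_n\otimes v_i,H_l^{[\omega]}(a_n\otimes v_j)\ra,
\]
where $\omega$ is the difference of the eigenvalues of $v_i$ and $v_j$. Letting $n\to\infty$, we see that this number is zero if $H_l^{[\omega]}$ is compact. In case (2) all the $H''_l$ are therefore diagonal, and in case (3) $H_1''$ commutes with $H_0''$. In both cases the $H_l''$ have a common eigenvector $v$. The projection on $\HH'\otimes v$ then contradicts irreducibility.\qed

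\begin{rem}
If the system splits, exchanging the factors $\C^d$ of two copies is a nontrivial symmetry. Under the hypothesis of Theorem~\ref{compact} it is therefore enough to check (f) at order two, as in finite dimension \cite{ZS}. We do not know whether this is true for every confining system.
\end{rem}

\section{Examples}\label{s-ex}

In this section $p=1$ and $U$ is any set satisfying (H3).

\subsection{1D potential well}

Let $H_0=-\partial_x^2+V$ on $(0,1)$, with Dirichlet conditions, and $H_1=W$, where $V,W\in L^\infty((0,1),\R)$. Connectedness of the coupling matrix is observed to be necessary for controllability in \cite[Remark~4.2]{CMSB}. Here it is also sufficient, whatever the resonances.

\begin{prop}
The system is controllable if and only if the graph on $\N$ whose edges are the pairs $(m,n)$ with $\la\phi_m,W\phi_n\ra\ne0$ is connected. If $W$ is strictly monotone, for instance $W(x)=x$, it is controllable for every $V$.
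\end{prop}

\begin{proof}
The eigenvalues are simple and $\lb_n=\pi^2n^2+O(1)$. Hence $W^{[\omega]}$ has finite rank for $\omega\ne0$, and Corollary~\ref{irr}(3) applies. By Lemma~\ref{sym}, an orthogonal projection $Q$ is a symmetry if and only if it is diagonal in the basis $(\phi_n)$ and commutes with $W$. This gives the first assertion.

If $W$ is strictly monotone, a projection commuting with $W$ commutes with all bounded multiplication operators. So $Q$ is the multiplication by a characteristic function. The ground state is an eigenvector of $Q$ and does not vanish on $(0,1)$. Therefore $Q\in\{0,I\}$.
\end{proof}

\subsection{1D harmonic oscillator}

Let $H_0=-\partial_x^2+x^2$ on $\R$ and $H_1=W$. In \cite[Proposition~6.4]{CMSB} the system is shown to be uncontrollable when $W$ is even, and controllable when $W$ is a Gaussian whose parameters satisfy a condition of algebraic independence.

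\begin{prop}
Let $W\in L^\infty(\R,\R)$ tend to $0$ at infinity. Then the system is controllable if and only if $W$ is not even.
\end{prop}

\begin{proof}
Index the Hermite functions by $n\ge0$. Uniformly on compact sets,
\[
\phi_n(x)=c_n\Big(\cos\big(\sqrt{2n+1}\,x-n\pi/2\big)+o(1)\Big),
\]
where $c_n>0$ and $c_n\to0$ \cite[\S8.22]{Sz}. In particular $\|W\phi_n\|\to0$. Each $W^{[\omega]}$ is thus a weighted shift whose weights tend to zero, and Corollary~\ref{irr}(3) applies. Let $J$ be the reflection $J\psi(x)=\psi(-x)$. If $W$ is even, then $(I+J)/2$ is a symmetry.

Assume that $W$ is not even, and let $Q$ be a diagonal projection commuting with $W$. Choose $c>0$ such that the bounded set $\Sigma=\{|W|>c\}$ has positive measure. Then $Q$ commutes with $\mathbf 1_\Sigma$. By the Riemann--Lebesgue lemma,
\[
\frac1{c_nc_{n+2}}\int_\Sigma\phi_n\phi_{n+2}\,dx\longrightarrow-\frac{|\Sigma|}2 .
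\]
For large $n$ the eigenvalues of $Q$ on $\phi_n$ and $\phi_{n+2}$ are therefore equal. Hence $Q$ differs by a finite matrix from $0$, $I$ or $(I\pm J)/2$.

In the last case $[J,W]=(W(-x)-W(x))J$ would have finite rank, which is impossible. So $Q$ or $I-Q$ is a finite matrix. Its range consists of analytic functions and is invariant under $\mathbf 1_\Sigma$, so it is zero. The system is thus irreducible.
\end{proof}

\subsection{A non-confining system}

\begin{prop}
There are discrete-spectrum systems, with $H_1$ bounded, that satisfy (b) but not (d). One can take $H_0$ with compact resolvent, or $H_0$ bounded.
\end{prop}

\begin{proof}
Let $\HH=\ell^2(\Z\setminus\{0\})$, with canonical basis $(e_n)$. For $n\ge1$ let $H_0e_{\pm n}=\pm\nu_ne_{\pm n}$, where $\nu_n=4^n$ in the first case and $\nu_n=1-4^{-n}$ in the second. Put
\[
S_0=e_1e_{-1}^*,\qquad S_n=e_{n+1}e_n^*-e_{-n}e_{-n-1}^*\quad(n\ge1),\qquad H_1=\sum_{n\ge0}(S_n+S_n^*).
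\]
The $S_n$ have distinct positive degrees, so they are frequency components of $H_1$. The operators $S_0,\dots,S_{n-1}$ and their adjoints are the standard generators of $\mathfrak{sp}(2n,\C)$ acting on $\operatorname{span}(e_{\pm1},\dots,e_{\pm n})$. By Lemmas~\ref{cone} and~\ref{bracket}, $\RR$ contains the compact symplectic group of this space, which is transitive on its unit sphere. Since $n$ is arbitrary, (b) holds.

On the other hand, $H_0$ and $H_1$ are skew-symmetric for the bounded bilinear form $\sum_{n\ge1}(x_ny_{-n}-x_{-n}y_n)$. Every element of $\RR$ preserves this form, so (d) fails.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AD} F.~Albertini and D.~D'Alessandro. Notions of controllability for bilinear multilevel quantum systems. {\em IEEE Trans. Automat. Control}, 48(8):1399--1403, 2003.

\bibitem{Bar} A.~A. Baranov. Finitary simple Lie algebras. {\em J. Algebra}, 219:299--329, 1999.

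\bibitem{Borel} A.~Borel. {\em Linear algebraic groups}, second edition. Springer, 1991.

\bibitem{BCCS} U.~Boscain, M.~Caponigro, T.~Chambrion, and M.~Sigalotti. A weak spectral condition for the controllability of the bilinear Schr\"odinger equation with application to the control of a rotating planar molecule. {\em Comm. Math. Phys.}, 311:423--455, 2012.

\bibitem{BCS} U.~Boscain, M.~Caponigro, and M.~Sigalotti. Multi-input Schr\"odinger equation: controllability, tracking, and application to the quantum angular momentum. {\em J. Differential Equations}, 256:3524--3551, 2014.

\bibitem{CS} M.~Caponigro and M.~Sigalotti. Exact controllability in projections of the bilinear Schr\"odinger equation. {\em SIAM J. Control Optim.}, 56(4):2901--2920, 2018.

\bibitem{CMSB} T.~Chambrion, P.~Mason, M.~Sigalotti, and U.~Boscain. Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:329--349, 2009.

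\bibitem{JK} V.~Jurdjevic and I.~Kupka. Control systems on semi-simple Lie groups and their homogeneous spaces. {\em Ann. Inst. Fourier}, 31(4):151--179, 1981.

\bibitem{Keyl} M.~Keyl. Quantum control in infinite dimensions and Banach--Lie algebras: pure point spectrum. arXiv:1812.09211.

\bibitem{Lon} D.~Lonigro. Rank-one quantum control in infinite dimensions with application to closed waveguides. arXiv:2612.48969.

\bibitem{RS} M.~Reed and B.~Simon. {\em Methods of modern mathematical physics. I. Functional analysis}. Academic Press, 1980.

\bibitem{Sz} G.~Szeg\H{o}. {\em Orthogonal polynomials}, fourth edition. American Mathematical Society, 1975.

\bibitem{ZS} R.~Zeier and T.~Schulte-Herbr\"uggen. Symmetry principles in quantum systems theory. {\em J. Math. Phys.}, 52:113510, 2011.

\end{thebibliography}
}

\end{document}
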